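# Ricci flow from the renormalisation of a critical geometric stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We take the flow approach to singular SPDEs to the critical dimension. We study the harmonic map heat flow from the two-dimensional torus into a Lie group with a left-invariant metric $g$, driven by white noise mollified at scale $\varepsilon$, at temperature $4\pi\beta/|\log\varepsilon|$. The metric satisfies a symmetry assumption, which holds for all left-invariant metrics on three-dimensional unimodular groups and all bi-invariant metrics on compact semisimple groups. For small fixed $\beta$, we prove that the solution converges without any counterterm. The limit is the harmonic map heat flow for the metric obtained by running the Ricci flow from $g$ for time $\beta$, multiplied at each point by an independent Brownian motion along that Ricci flow.

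**Contents.** 1 Introduction. 2 A flow for group-valued fields. 3 Analytic tools on forces. 4 Stochastic estimates. 5 Renormalisation of the couplings. 6 Main results.

## 1 Introduction

Regularity structures [Hai14, BHZ19, CH16, BCCH21] and paracontrolled calculus [GIP15] solve singular SPDEs under one standing hypothesis, subcriticality. The same is true of the renormalisation group approach. It was started by Kupiainen [Kup16] with discrete scales, made systematic by Duch [Duc21] by means of the Polchinski flow [Pol84], and extended to non-polynomial equations by Chandra and Ferdinand [CF24]. Bruned and Minguella [BM25] computed its counterterms and identified them with the BPHZ ones. In all these works only finitely many terms of the expansion diverge.

The flow equation was invented for critical theories, where every order diverges and the coupling constants change with the scale. One of the best known predictions for such theories is due to Polyakov [Poly75] and Friedan [Fri85]: for random maps from a surface to a Riemannian manifold, the target metric evolves under a change of scale by the Ricci flow. The corresponding SPDE is the geometric stochastic heat equation
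$$\partial_tu=\nabla_{\partial_iu}\partial_iu+\sqrt2\,\lambda\,\sigma(u)\xi_\varepsilon,\qquad \sigma\sigma^*=g^{-1}.\tag{1.1}$$
It is a system of the type considered in [BM25]. In one space dimension it is subcritical and was solved in [BGHZ22]. In two dimensions it is critical.

In this work we prove the prediction for (1.1) in two dimensions, when the target is a Lie group $\mathsf G$ with a left-invariant metric satisfying Assumption 2.1. Put $\lambda^2=4\pi\beta/|\log\varepsilon|$ with $\beta$ small and fixed, and let $\partial_sg_s=-2\,\mathrm{Ric}(g_s)$, $g_0=g$. For smooth initial data we show that
$$u_\varepsilon(z)\longrightarrow\bar u(z)\,\mathsf B^z_\beta\tag{1.2}$$
in finite-dimensional distributions. Here $\bar u$ is the deterministic harmonic map heat flow into $(\mathsf G,g_\beta)$, and the $\mathsf B^z$ are independent Brownian motions on $\mathsf G$ with generator $\Delta_{g_{\beta-r}}$ at time $r$. The convergence holds as long as $\bar u$ is smooth. We do not treat large $\beta$ or general target manifolds.

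Let us place this result in the literature. The logarithmic scaling of the noise is the one used for the two-dimensional stochastic heat and KPZ equations [CSZ17, CSZ20], the anisotropic KPZ and Burgers equations [CET23, CGT24], and the four-dimensional Anderson Hamiltonian [GR26]. These works use linearity, the Cole–Hopf transform or a Gaussian invariant measure, none of which is available for (1.1). The closest result in form is that of Dunlap and Gu [DG22], who found a diffusion indexed by the logarithm of the scale in the nonlinear multiplicative heat equation. That equation has no gradient nonlinearity. For the sigma model, the Ricci flow has been derived at the level of formal series [Fri85, GW18], the dynamic was studied perturbatively in [BJY80], and a hierarchical version was constructed in [GK86]. For (1.1) with a fixed coloured noise, see [Hoc18]. To our knowledge, (1.2) is the first limit theorem for (1.1) in the critical dimension in which the metric is renormalised.

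We now describe the method. At each scale we write $u=\psi e^\eta$, as in Polyakov's background field decomposition, and solve exactly for $\eta$. This gives an effective equation for $\psi$, whose force is a holomorphic functional of the current $\psi^{-1}\nabla\psi$. As in [BM25], the force is localised by a Taylor expansion. This leaves three marginal couplings: a diffusivity, a connection and a noise covariance. Analytic norms on small fields go back to Gawędzki and Kupiainen [GK85], and the use of a flow for cumulants is taken from [Duc21].

The usual obstacle in a critical problem is the control of large fields. We show that the effective force is sub-Gaussian with variance $O(\lambda^2)$, uniformly over all the scales. A large field in a given box then has probability $e^{-c/\lambda^2}=\varepsilon^{c/(4\pi\beta)}$. Since there are $O(\varepsilon^{-4})$ boxes, for small $\beta$ no large field occurs at all.

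The main steps are the following.

- Proposition 2.4: the exact effective equation.
- Proposition 4.2: sub-Gaussian bounds, uniformly in the scale.
- Proposition 5.3: the one-loop coefficient.
- Theorem 6.1: the couplings follow the Ricci flow.
- Theorem 6.2: convergence of the solution.

## 2 A flow for group-valued fields

### 2.1 The equation

Let $\mathsf G$ be a connected Lie group with Lie algebra $\mathfrak g$ and a left-invariant metric $g$. We identify tangent vectors with elements of $\mathfrak g$ by left translation. We write $\Lambda(X)Y=\nabla_XY$ for the Levi-Civita connection on left-invariant fields, so that $\Lambda(X)$ is skew-symmetric, and we set $B_g(X,Y)=\frac12(\Lambda(X)Y+\Lambda(Y)X)$.

For $z=(t,x)\in\mathbb R\times\mathbb R^2$ let $|z|=|t|^{1/2}+|x|$ and $Lz=(L^2t,Lx)$. Repeated indices $i\in\{1,2\}$ are summed. The *current* of a $\mathsf G$-valued map $u$ is $J_i=u^{-1}\partial_iu$, and we put
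$$\mathcal Lu=u^{-1}\partial_tu-\partial_iJ_i.$$
Let $\xi$ be a $\mathfrak g$-valued white noise with covariance $g^{-1}$. Fix a smooth compactly supported $\chi$, radial in $x$ and of integral one, and let $\xi_\varepsilon=\varepsilon^{-4}\chi(\cdot/\varepsilon)*\xi$. With a left-invariant frame $\sigma$, equation (1.1) on $\mathbb R_+\times\mathbb T^2$ reads
$$\mathcal Lu=B_g(J_i,J_i)+\sqrt2\,\lambda\,\xi_\varepsilon,\qquad u(0)=u_0,\qquad\lambda^2=\frac{4\pi\beta}{|\log\varepsilon|}.\tag{2.1}$$
For smooth $u_0$ it has a unique maximal classical solution $u_\varepsilon$.

**Assumption 2.1.** The group $\Gamma$ of automorphisms of $\mathfrak g$ which preserve $g$ fixes no non-zero vector.

This holds for bi-invariant metrics on compact semisimple groups. It holds for every left-invariant metric on a three-dimensional unimodular group, because changing the signs of two vectors of a Milnor frame [Mil76] is an isometric automorphism. It implies that $\sum_a\Lambda(e_a)e_a=0$ for an orthonormal basis $(e_a)$, so that $\Delta_g=\sum_ae_a^2$.

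**Constants.** We choose a large $L$, then a small $\theta$, then $\beta\le1$, and finally let $\varepsilon\to0$. Constants denoted by $C$ or hidden in $\lesssim$ do not depend on $L$ and $\theta$. The constant $C_L$ may depend on $L$, so $C_L\theta$ is as small as we wish.

Replacing $(g,\beta)$ by $(cg,c\beta)$ changes neither (2.1) nor (1.2). We may therefore assume that $|[X,Y]|\le\theta^2|X||Y|$, where $|\cdot|$ is the norm of $g$. We call a metric $\tilde g$ *admissible* if it is $\Gamma$-invariant and $g/2\le\tilde g\le2g$. For such a metric $|B_{\tilde g}|\lesssim\theta^2$ and $|\mathrm{Ric}(\tilde g)|\lesssim\theta^4$. Hence the Ricci flow $g_s$, which is an ODE here, exists and is admissible for $s\le1$.

### 2.2 Forces

Let $Q_z=(t-1,t]\times B(x,1)$ and
$$|f|_z=\sup_{Q_z}\big(|f|+|\nabla f|+|\nabla^2f|\big),\qquad|J|_z^+=|J|_z+\sup_{Q_z}|\partial_tJ|,\qquad\|J\|=\sup_z|J|^+_z.$$
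From now on $J$ may be any pair of $\mathfrak g_{\mathbb C}$-valued functions.

**Definition 2.2 (Force).** A force is a holomorphic map $J\mapsto F[J]$ from $\{\|J\|<1\}$ to $\mathfrak g_{\mathbb C}$-valued functions, which is real for real $J$, is causal, and has finite local norms
$$\|F\|_z=\sup_J|F[J]|_z+\sup_J\sup\big\{|DF[J]H|_z:\ |H|^+_y\le e^{|y-z|}\text{ for all }y\big\}.$$
Causal means that $F[J](t,\cdot)$ depends only on $J$ up to time $t$. We set $\|F\|=\sup_z\|F\|_z$.

Functions are regarded as forces that do not depend on $J$. The map $DF[0]$ extends by continuity to polynomially growing $H$. We also use the weighted norms
$$[\![F]\!]_z=\sup_ye^{-|y-z|/10}\|F\|_y,\qquad[\![J]\!]_z=\sup_ye^{-|y-z|/10}|J|_y^+.$$
Sums over space-time points are taken over $(\frac12\mathbb Z)^3$.

### 2.3 One step of the flow

Let $G$ be the heat kernel. Fix a kernel $K$ supported in $[0,1]\times B(0,1)$, radial in $x$, equal to $G$ near the origin, smooth elsewhere, and such that $\int K=0$. Then $(\partial_t-\Delta)K=\delta-\rho$, where $\rho$ is smooth and $\int\rho=1$. We write
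$$K^L=L^{-2}K(\cdot/L),\qquad\rho^L=L^{-4}\rho(\cdot/L),\qquad J_L=L^{-1}J(\cdot/L).$$
Let $T(\eta)=(1-e^{-\mathrm{ad}\,\eta})/\mathrm{ad}\,\eta$. If $\psi$ has current $J$, then $\psi e^\eta$ has current $J^\eta=e^{-\mathrm{ad}\,\eta}J+T(\eta)\nabla\eta$, and
$$\mathcal L(\psi e^\eta)=e^{-\mathrm{ad}\,\eta}\mathcal L\psi+T(\eta)(\partial_t-\Delta)\eta-\partial_i(e^{-\mathrm{ad}\,\eta})J_i-\partial_i(T(\eta))\partial_i\eta.\tag{2.2}$$
This suggests solving for $f$ the equation
$$e^{-\mathrm{ad}\,\eta}\rho^L*f+T(\eta)(f-\rho^L*f)-\partial_i(e^{-\mathrm{ad}\,\eta})J_i-\partial_i(T(\eta))\partial_i\eta=F[J^\eta],\qquad\eta=K^L*f.\tag{2.3}$$
It has the form $f=F[J^\eta]+q(f,J)$, where every term of $q$ contains a Lie bracket with $\eta$ or $\nabla\eta$. Since $\nabla K\in L^1$ and $\partial_t\eta=\Delta\eta+f-\rho^L*f$, we have $\|\eta\|+\|\nabla\eta\|\le C_L\sup_z|f|_z$. So for $\|F\|\le1/C_L$ and $\|J\|<1/2$, the contraction principle gives a unique small solution $f[J]$. It is causal and holomorphic in $(F,J)$.

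**Definition 2.3 (Effective force).** We set
$$\mathcal RF[J]=L^2(\rho^L*f[J_L])(L\,\cdot),\qquad\mathcal TF[J]=L^2(\rho^L*F[J_L])(L\,\cdot),\qquad\mathcal S=\mathcal R-\mathcal T.$$

**Proposition 2.4.** Let $\|F\|\lesssim\theta$ and let $\psi$ have current $J$ with $\|J\|<1$. Put $\eta=K^L*f[J_L]$ and $u=\psi(\cdot/L)e^\eta$. Then the current $J^\flat=(J_L)^\eta$ of $u$ satisfies $\|J^\flat\|<1$, and
$$\mathcal Lu-F[J^\flat]=L^{-2}e^{-\mathrm{ad}\,\eta}\big(\mathcal L\psi-\mathcal RF[J]\big)(\cdot/L).\tag{2.4}$$
If $F$ vanishes for $t\le0$, so do $\eta$ and $\mathcal RF$.

*Proof.* We have $\|J^\flat\|\le C/L+C_L\theta$. The identity is the difference of (2.2) and (2.3), and the last claim follows from causality. ∎

## 3 Analytic tools on forces

### 3.1 Bounds on one step

By the definition of $\mathcal T$,
$$\|\mathcal TF\|_z\lesssim L^{-2}\sum_{|y-Lz|\le5L}\|F\|_y,\qquad\text{with }L^{-3}\text{ in place of }L^{-2}\text{ if }F[0]=0.\tag{3.1}$$
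On functions, $\mathcal T^nX=\ell^2(\bar\rho_n*X)(\ell\,\cdot)$, where $\ell=L^n$ and $\bar\rho_n=\rho^L*\dots*\rho^{L^n}$. The Fourier transform of $\ell^4\bar\rho_n(\ell\,\cdot)$ is $\hat\rho$ times a function that grows at most linearly, uniformly in $n$ and in large $L$. Hence
$$|\partial^\alpha\bar\rho_n|\lesssim\ell^{-4-|\alpha|},\qquad\bar K_n:=\sum_{k=1}^nK^{L^k}*\bar\rho_{k-1}=G-G*\bar\rho_n=G+O(\ell^{-2}),\tag{3.2}$$
where $|\alpha|$ is the parabolic degree and $\bar\rho_0=\delta$. Both kernels are supported in $\{t\ge0,\ |z|\lesssim\ell\}$.

**Lemma 3.1.** We have $\mathcal S(0)=0$. For $\|F\|\lesssim\theta$ and $2\le p\le4$,
$$\|D\mathcal S[F]H\|_z\le C_L\theta[\![H]\!]_{Lz},\qquad\|D^p\mathcal S[F](H_1,\dots,H_p)\|_z\le C_L\prod_j[\![H_j]\!]_{Lz}.\tag{3.3}$$
The higher derivatives of $(F,J)\mapsto(\eta,J^\flat)$ obey the same bound as $D^p\mathcal S$. A variation $(\delta F,\delta J)$ produces
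$$[\![\delta\eta]\!]_{Lz}+[\![\delta J^\flat]\!]_{Lz}\le CL^{-1}[\![\delta J]\!]_z+C_L[\![\delta F]\!]_{Lz}.\tag{3.4}$$

*Proof.* The kernels $K$ and $\rho$ have compact support. By the definition of $\|F\|$, the linearisation of (2.3) is therefore also a contraction for the norms $\sup_ye^{-\alpha|y-Lz|}|f|_y$, $0\le\alpha\le1$. This bounds the first derivative of $(F,J)\mapsto f$ in these norms. The derivative in $J$ is $O(\theta)$, which gives (3.4).

By Cauchy's estimate, a higher derivative is bounded if one argument is measured with the weight $\alpha=1$ and the others with no weight. Decompose each argument by a smooth partition of unity into shells at distance $n_j$ from $Lz$, and put the weight on the outermost shell. The series $\sum e^{-\max n_j}\prod e^{n_j/10}$ converges when there are fewer than ten arguments. This proves the bounds on higher derivatives, including the derivative in $J$ contained in $\|\cdot\|_z$.

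Finally, $D\mathcal S[0]$ comes from $q$ only, so it is $O(C_L\theta^2)$. The first bound in (3.3) then follows from the case $p=2$. ∎

### 3.2 Localisation

**Lemma 3.2.** Let $\ell\ge10$ and $\|J\|<1$. For every force $F$ and every $y=(t_y,x_y)$ we have, in the norm $|\cdot|_y$,
$$F[J_\ell]=F[0]+DF[0]\big(J_\ell(y)+(x-x_y)\cdot\nabla J_\ell(y)\big)+\tfrac12D^2F[0]\big(J_\ell(y),J_\ell(y)\big)+O(\ell^{-3}\|F\|_y).$$
The same bound holds for the derivative of the remainder in any direction $H$ with $|H|^+_{y'}\le e^{|y'-y/\ell|}$.

*Proof.* Since $\|J_\ell\|\lesssim\ell^{-1}$, Cauchy's estimate bounds the terms of degree at least three. By interpolation between $\partial_tJ$ and $\nabla^2J$, the function $\nabla J$ is Lipschitz for the parabolic distance. Hence, up to a polynomial weight, $J_\ell$ differs from its affine approximation at $y$ by $O(\ell^{-3})$ and from $J_\ell(y)$ by $O(\ell^{-2})$. Use the first fact in the linear term and the second in the quadratic term. The argument for the derivative is the same. ∎

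Evaluating at $y$ gives coefficients $|X^d(y)|\lesssim\|F\|_y$, linear in $F$, such that
$$F[J_\ell](y)=X^0+\ell^{-1}X^1J+\ell^{-2}\big(X^2\nabla J+X^3(J,J)\big)+O(\ell^{-3}\|F\|_y),\tag{3.5}$$
where $J$ is evaluated at $y/\ell$.

We call a force $M$ *symmetric* if it is equivariant under $\Gamma$ and under the isometries of $\mathbb R^2$. In this case $X^0=0$ by Assumption 2.1, and $X^1=0$ by the symmetry $x\mapsto-x$. If $M$ is also invariant under time translations, then
$$X^2\nabla J+X^3(J,J)=a\,\partial_iJ_i+b(J_i,J_i)$$
for a linear map $a$ and a symmetric bilinear map $b$ on $\mathfrak g$. We call $(a,b)$ the *couplings* of $M$.

**Lemma 3.3.** Let $M$ be symmetric and invariant under time translations. Then $\|\mathcal TM\|\lesssim|a|+|b|+L^{-1}\|M\|$. If $\|M\|\lesssim\theta$, then $\mathcal RM$ has the same couplings as $M$.

*Proof.* The bound follows from (3.5). For the second claim, take a smooth $J$ and let $\ell\to\infty$. Put $f_0=\ell^{-2}(a\,\partial_iJ_i+b(J_i,J_i))(\cdot/\ell)$. Since $\int K=0$, we have $K^L*f_0=O(\ell^{-3})$. Thus $f_0$ solves (2.3) for $J_\ell$ up to $O(\ell^{-3})$, and so $f[J_\ell]=f_0+O(\ell^{-3})$. ∎

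### 3.3 Truncation

Let $\omega$ be a smooth radial probability density supported in $B(0,1)$. Let $\vartheta$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We set
$$\mathcal CF[J](t,x)=F[J](t,x)\int\omega(x-x')\,\vartheta\big(\|F\|_{(t,x')}/\theta\big)\,dx'.$$
The map $\mathcal C$ is causal and commutes with all the symmetries. It satisfies
$$\|\mathcal CF\|\lesssim\theta,\qquad\|\mathcal CF-\mathcal CF'\|_z\lesssim\sup_{|y-z|\le3}\|F-F'\|_y,\tag{3.6}$$
and $\mathcal CF=F$ on $Q_z$ if $\|F\|_y\le\theta$ for $|y-z|\le3$. Starting from any bare force $\hat F_0$, we can now define for all $k$
$$F_k=\mathcal C\hat F_k,\qquad\hat F_{k+1}=\mathcal RF_k.\tag{3.7}$$
The unit of length at level $k$ is $L^k$ times the unit at level $0$.

**Lemma 3.4.** Consider two sequences of the form (3.7).

1. If the bare forces agree on the ball of centre $z$ and radius $r$, in the units of level $k$, then $\|F_k-F_k'\|_z\lesssim\theta e^{-r}$.
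2. We have $\sum_z\|F_{k+1}-F'_{k+1}\|_z\le\frac12\sum_y\|F_k-F_k'\|_y$.

*Proof.* For $r\le20$ the first claim follows from (3.6), and this fixes its constant $C_1$. For $r>20$ it is clear when $k=0$. By induction, (3.1), (3.3) and (3.6) give at the next level the bound $CL^2C_1\theta e^{-L(r-10)/10}$, which is at most $C_1\theta e^{-r}$. The same three estimates give the second claim with the factor $CL^{-2}+C_L\theta$. ∎

## 4 Stochastic estimates

We measure lengths at level $0$ in units of $\varepsilon$. Equation (2.1) is invariant under this rescaling, and its noise becomes $\lambda\zeta$ with $\zeta=\sqrt2\,\chi*\xi$. We apply (3.7) to three bare forces.

- The *stationary model* has $\hat F_0[J]=B_g(J_i,J_i)+\lambda\zeta$, with $\xi$ a white noise on $\mathbb R\times\mathbb R^2$.
- The *half-space model* has the same bare force multiplied by $\mathbf 1_{t>0}$.
- The *periodic model* is the half-space model with $\xi$ of spatial period $1/\varepsilon$.

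This section concerns the first two, and $g$ may be replaced by any admissible metric. We write
$$M_k=\mathbb EF_k,\qquad N_k=F_k-M_k,\qquad X_k=F_k[0].$$
The force $M_k$ is symmetric, so $X_k$ is centred. When the two models must be distinguished, the half-space one carries a superscript $+$.

For jointly stationary fields let $\langle X,Y\rangle=\int\mathrm{Cov}(X(z),Y(0))\,dz$. This form vanishes on derivatives, and $\langle\mathcal TX,\mathcal TY\rangle=\langle X,Y\rangle$. The couplings at level $k$ are defined in the stationary model by
$$c_k=(a_k,b_k,\Sigma_k),\qquad\Sigma_k=\lambda^{-2}\langle X_k,X_k\rangle,$$
where $(a_k,b_k)$ are the couplings of $M_k$.

For a random force $F$, let $F^{z,r}$ be obtained by resampling the white noise outside the ball $B(z,r)$. We set
$$|\!|\!|F|\!|\!|_p=\sup_z\sup_{r\ge0}e^r\,\big\|\,\|F-F^{z,r}\|_z\big\|_{L^p},\qquad|\!|\!|F|\!|\!|=\sup_{p\ge2}p^{-1/2}|\!|\!|F|\!|\!|_p.$$
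The case $r=0$ controls $\|F-\mathbb EF\|_z$. Resampling outside any set containing $B(z,r)$ obeys the same bound, up to a factor $2$.

**Lemma 4.1.** Let $X$ be a centred random field, and let $[\varphi]_q$ be the $\ell^q$ norm of the $L^1$ norms of $\varphi$ on unit boxes. If $\|X(y)-X^{y,r}(y)\|_{L^p}\le\nu\sqrt p\,e^{-r}$ for all $y$, $r$ and $p\ge2$, then
$$\Big\|\int\varphi X\Big\|_{L^p}\lesssim\nu\sqrt p\,[\varphi]_2.$$
If the hypothesis holds with $p$ in place of $\sqrt p$, the bound is $\nu(\sqrt p\,[\varphi]_2+p\,[\varphi]_\infty)$.

*Proof.* Let $X_{(r)}(y)$ be the conditional expectation of $X(y)$ given the noise in $B(y,r)$. Then $X=\sum_{r\ge0}(X_{(r+1)}-X_{(r)})$, and the $r$-th term has sub-Gaussian (respectively sub-exponential) norm $\lesssim\nu e^{-r}$. Its integrals over unit boxes split into $O((1+r)^4)$ families of independent variables. Apply Hoeffding's (respectively Bernstein's) inequality [Ver18, Chapter 2] to each family and sum. ∎

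**Proposition 4.2.** There is a constant $A$, independent of $L$ and $\theta$, such that the following holds for small $\lambda$ and all $k$. If $|a_j|+|b_j|\le\theta^{3/2}$ and $|\Sigma_j|\le5$ for all $j<k$, then in both models
$$\|\mathbb E\hat F_k\|\le\theta/2,\qquad|\!|\!|F_k|\!|\!|\le A\lambda,\qquad|\!|\!|\hat F_k|\!|\!|\lesssim A\lambda.$$
In particular $\mathbb P(\|\hat F_k-\mathbb E\hat F_k\|_z>r)\le2e^{-cr^2/\lambda^2}$.

*Proof.* For $k=0$ the bounds hold with a constant independent of $A$. We assume them up to $k$ and prove them for $k+1$. The parameter $L$ is large compared with $A$.

*Step 1: the mean.* In the stationary model, Lemmas 3.1 and 3.3 give
$$\|\mathbb E\hat F_{k+1}\|\lesssim\theta^{3/2}+L^{-1}\theta+C_L\theta^2.$$
By (3.5), the same bound holds for $\mathcal T(\mathbf 1_{t>0}M_k)$. The force $M_k^+-\mathbf 1_{t>0}M_k$ is symmetric, and its local norm is $\lesssim\theta e^{-\sqrt t}$ by Lemma 3.4. By (3.5) its value on $J_L$ is $O(L^{-2}\theta e^{-\sqrt t})$. After integration against $\rho^L$, its image under $\mathcal T$ is $O(L^{-2}\theta)$. This proves the first bound in both models.

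*Step 2: the nonlinear part and large radii.* If the noise is resampled outside $B(Lz,Lr)$ at level $k$, it is unchanged on $B(y,Lr-|y-Lz|)$. Therefore (3.3) and (3.1) give
$$|\!|\!|\mathcal S(F_k)|\!|\!|\le C_L\theta A\lambda\le\lambda,\qquad\big\|\,\|\mathcal TF_k-(\mathcal TF_k)^{z,r}\|_z\big\|_{L^p}\le CL^2e^{-L(r-5)}A\lambda\sqrt p\le\lambda\sqrt p\,e^{-r}\tag{4.1}$$
for $r\ge10$. It remains to estimate the moments of $\|\mathcal TN_k\|_z$.

*Step 3: the terms that depend on $J$.* Insert (3.5) into $\mathcal T(N_k-X_k)$. The remainder contributes $O(L^{-1}A\lambda\sqrt p)$. The other terms have the form
$$L\int\varphi(y)X^1(Ly)\,dy,\qquad\int(\varphi+\partial_i\varphi_i)(y)X^2(Ly)\,dy,\qquad\int\varphi(y)X^3(Ly)\,dy.$$
The test functions are supported in a fixed ball $D$ around $z$, and their images under $\partial_t-\Delta$ are bounded uniformly in $J$. The same holds for the derivative in $J$.

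Writing $\varphi=G*(\partial_t-\Delta)\varphi$, we bound the integrals, for all $J$ at once, by the $L^1(D)$ norms of $U^d(y')=\int_DG(y-y')X^d(Ly)\,dy$ and of $\nabla U^2$. By Lemma 4.1,
$$\|U^d(y')\|_{L^p}\lesssim L^{-2}(\log L)^{1/2}A\lambda\sqrt p,\qquad\|\nabla U^2(y')\|_{L^p}\lesssim L^{-1}A\lambda\sqrt p.$$
Hence $\|\mathcal T(N_k-X_k)\|_z$ has $L^p$ norm at most $\lambda\sqrt p$.

*Step 4: the marginal term.* Lemma 4.1 and the Sobolev embedding give $\|\,|\mathcal TX_k|_z\|_{L^p}\lesssim A\lambda\sqrt p$. This proves the bound on $|\!|\!|\hat F_{k+1}|\!|\!|$. The argument so far also shows that
$$|\!|\!|\mathcal TF|\!|\!|\lesssim|\!|\!|F|\!|\!|\tag{4.2}$$
for every random force. To close the induction we must remove the factor $A$. We claim that
$$\big\|\,|\mathcal TX_k|_z\big\|_{L^p}\lesssim\lambda\sqrt p\qquad\text{for }p\le\theta^2/\lambda^2.\tag{4.3}$$

The linearisation of (2.3) at $F=M_{j-1}$ and $J=0$ is $f=X_{j-1}+DM_{j-1}[0](\nabla K^L*f)$. The last term is a spatial derivative, because $DM_{j-1}[0]$ commutes with spatial translations. For $1\le j\le k$ we can therefore write
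$$X_j=\mathcal TX_{j-1}+\mathrm{div}\,W_j+Y_j,\tag{4.4}$$
where $W_j$ and $Y_j$ are centred and
$$|\!|\!|W_j|\!|\!|\le C_L\|DM_{j-1}[0]\|\,A\lambda,\qquad|\!|\!|Y_j|\!|\!|_p\lesssim\theta^{-1}A^2\lambda^2p.\tag{4.5}$$
Indeed, $Y_j$ has two parts. The first is the second order Taylor remainder of $\mathcal S$, which (3.3) bounds by $C_LA^2\lambda^2p$. The second is $(\mathcal C\hat F_j-\hat F_j)[0]$. It is Lipschitz in $\hat F_j$ and vanishes unless $\|\hat F_j-\mathbb E\hat F_j\|_y\ge\theta/2$ at a nearby point. Bound the indicator of this event by $2\theta^{-1}\|\hat F_j-\mathbb E\hat F_j\|_y$ and use Hölder's inequality.

Let $n$ be the smallest integer with $L^n\ge\lambda^{-10}$, or $k+1$ if that is smaller. Iterating (4.4),
$$\mathcal TX_k=\mathcal T^nX_{k+1-n}+\sum_{m=1}^{n-1}\mathcal T^m(\mathrm{div}\,W+Y)_{k+1-m}.$$
By (3.2), Lemma 4.1 and $\lambda\sqrt p\le\theta$, the $L^p$ norm of the sum is at most
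$$C\lambda\sqrt p\sum_{m=1}^{n-1}\big(C_L\theta AL^{-m}+A^2\lambda/\theta+A^2L^{-2m}\big)\le\lambda\sqrt p,$$
since $n\lesssim|\log\lambda|$.

If $n=k+1$, Lemma 4.1 bounds the remaining term by $C\lambda\sqrt p$. Otherwise put $\ell=L^n$, $j=k+1-n$ and $r=\lambda^{-1}$. We must bound $\int\varphi X_j$, where $\varphi$ is smooth at scale $\ell$ and of size $\ell^{-2}$. Replace $X_j(y)$ by its conditional expectation given the noise in $B(y,r)$. The error is $O(e^{-r/2}\sqrt p)$.

Cut space-time into parabolic boxes of side $r$. The integrals over these boxes split into boundedly many families of independent variables. Each of them is bounded by $C\theta r^4\ell^{-2}\lesssim\lambda^{16}$. The covariance of $X_j$ is $O(A^2\lambda^2e^{-|y|/2})$, so each has variance
$$\lesssim r^4\ell^{-4}\lambda^2\big(|\Sigma_j|+A^2/r\big).$$
This is also true in the half-space model. Indeed $X_j^+-X_j=O(e^{-\sqrt r})$ for $t\ge r$, and the strip $0<t<r$ fills at most a fraction $1/r$ of a box. Bernstein's inequality for bounded variables now gives the bound $C(\lambda\sqrt p+\lambda^{16}p)$. This proves (4.3).

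*Step 5: conclusion.* For $p\le\theta^2/\lambda^2$, Steps 2–4 and (3.6) give $|\!|\!|F_{k+1}|\!|\!|_p\lesssim\lambda\sqrt p$. For larger $p$, we use $\|F_{k+1}\|\lesssim\theta\le\lambda\sqrt p$ when $r\le20$, and (4.1) when $r>20$. None of these constants depends on $A$, so the induction closes for $A$ large. ∎

## 5 Renormalisation of the couplings

We now work in the stationary model. From here on, the constants in $O(\cdot)$ may depend on $L$ and $\theta$, but never on the level.

### 5.1 The flow of the cumulants

For $2\le p\le4$, the $p$-th cumulant of a random force acts on $p$-linear forms $\Phi$. For instance $\mathrm{cum}_2(N)(\Phi)=\mathbb E\,\Phi(N,N)$ if $N$ is centred. We use the norm
$$\|\kappa\|=\sup\Big\{e^{\mathrm{diam}(z_1,\dots,z_p)/10}|\kappa(\Phi)|:\ |\Phi(H_1,\dots,H_p)|\le\prod_j\|H_j\|_{z_j}\Big\}.$$
The points $z_j$ split into two groups whose distance is at least a third of their diameter. Resampling the noise away from each group shows that
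$$\|\mathrm{cum}_p(H_1,\dots,H_p)\|\lesssim\prod_j|\!|\!|H_j|\!|\!|_p.\tag{5.1}$$
The *state* at level $k$ is
$$\mathbf s_k=(M,\kappa_2,\kappa_3,\kappa_4)=\big(M_k,\ \lambda^{-2}\mathrm{cum}_2(N_k),\ \lambda^{-4}\mathrm{cum}_3(N_k),\ \lambda^{-4}\mathrm{cum}_4(N_k)\big).$$
Note the power $\lambda^{-4}$ in $\kappa_3$. The couplings $c_k$ are bounded linear functions of $\mathbf s_k$.

**Lemma 5.1.** Let $\mathcal U=\mathcal T+D\mathcal S[M]$. For stationary $\kappa_p$,
$$\|\mathcal U^{\otimes p}\kappa_p\|\le\tfrac12\|\kappa_p\|\quad(p=3,4),\qquad\|\mathcal U^{\otimes2}\kappa_2\|\le\tfrac12\|\kappa_2\|+C|\Sigma(\kappa_2)|.\tag{5.2}$$
As long as the hypothesis of Proposition 4.2 holds, the states are uniformly bounded. Denoting the next level by a prime, they satisfy
$$\begin{aligned}M'&=\mathcal RM+O(\lambda),&\kappa_2'&=\mathcal U^{\otimes2}\kappa_2+O(\lambda),\\ \kappa_4'&=\mathcal U^{\otimes4}\kappa_4+O(\lambda),&\kappa_3'&=\mathcal U^{\otimes3}\kappa_3+\mathcal P(M,\kappa_2,\kappa_4)+O(\lambda),\end{aligned}\tag{5.3}$$
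and
$$c'=c+\lambda^2\,\mathcal I(\mathbf s)+O(\lambda^3).\tag{5.4}$$
The maps $\mathcal P$ and $\mathcal I$ do not depend on $\lambda$ and are Lipschitz on bounded sets of states.

*Proof.* Decompose the arguments of $\Phi\circ\mathcal U^{\otimes p}$ by a partition of unity at the unit scale. By (3.1) and (3.3), the piece at $y$ of the $j$-th argument has weight
$$CL^{-2}\mathbf 1_{|y-Lz_j|\le6L}+C_L\theta e^{-|y-Lz_j|/10}.$$
Summing against the decay of $\kappa_p$ gives the operator norm $CL^{4-2p}+C_L\theta$. This settles $p=3,4$.

For $p=2$, split $N=N[0]+(N-N[0])$. Every term involving the second part gains a factor $L^{-1}$ by (3.1). What remains is $L^4\iint\phi(y,y')\,\mathsf C(Ly-Ly')\,dy\,dy'$, where $\mathsf C$ is the normalised covariance of $N[0]$ and $\phi$ is smooth with bounded support. This equals $\Sigma\int\phi(y,y)\,dy$ up to $CL^{-1}\|\kappa_2\|$. This proves (5.2).

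By Proposition 4.2, the truncation is active near a given point with probability $O(e^{-c\theta^2/\lambda^2})$. Its effect on the means and on each seminorm $|\!|\!|\cdot|\!|\!|_q$ is therefore $O(\lambda^{10})$. Taylor's formula and (3.3) give
$$F_{k+1}=\mathcal RM_k+\mathcal UN_k+Z_2+Z_3+Z_4,\qquad Z_p=\tfrac1{p!}D^p\mathcal S[M_k](N_k,\dots,N_k)\quad(p=2,3),$$
where $\|\mathbb EZ_p\|+|\!|\!|Z_p|\!|\!|_q=O(\lambda^p)$ for $p=2,3,4$ and every $q$. Expand the cumulants by multilinearity and use (5.1). This gives (5.3), with $\lambda^4\mathcal P$ the sum of the three terms of the type $\mathrm{cum}_3(\mathcal UN_k,\mathcal UN_k,Z_2)$.

By Lemma 3.3, the increment of $(a,b)$ consists of the couplings of $\mathbb EZ_2$, up to $O(\lambda^3)$. Since $\mathcal UN_k[0]=\mathcal TX_k+\mathrm{div}\,W_{k+1}$, the increment of $\lambda^2\Sigma$ is
$$\langle\mathcal TX_k,Z_2+Z_3\rangle+\langle Z_2+Z_3,\mathcal TX_k\rangle+\langle Z_2,Z_2\rangle+O(\lambda^5),$$
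with the $Z_p$ evaluated at $J=0$.

We express all these quantities through the cumulants of $N_k$. Then $\lambda^{-2}\mathbb EZ_2$ is linear in $\kappa_2$, and $\lambda^{-4}\langle\mathcal TX_k,Z_2\rangle$ is linear in $\kappa_3$. The other terms, and $\lambda^4\mathcal P$, are $\lambda^4$ times a linear function of $\kappa_4$ and $\kappa_2\otimes\kappa_2$. Only connected pairings occur, so the sums over positions converge. By (3.3) the coefficients are Lipschitz in $M$. This proves (5.4).

Finally, $\kappa_2$ and $\kappa_4$ are bounded by (5.1). The bare noise is Gaussian, so $\kappa_3$ is bounded at level $0$. It stays bounded by (5.2) and (5.3). ∎

For an admissible metric let $c(\tilde g)=(0,B_{\tilde g},2\tilde g^{-1})$.

**Lemma 5.2.** Two bounded sequences of states satisfying (5.3) obey
$$\|\mathbf s_k-\tilde{\mathbf s}_k\|=O\big((3/4)^k+\lambda+\max_{j<k}|c_j-\tilde c_j|\big).\tag{5.5}$$
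For every admissible $\tilde g$, the system (5.3) with $\lambda=0$ has a fixed point $\mathbf s^*(\tilde g)$ with couplings $c(\tilde g)$. It is Lipschitz in $\tilde g$, and its mean force satisfies $DM^*[0]=0$. Moreover, for the model with metric $\tilde g$,
$$\mathcal I(\mathbf s^*(\tilde g))=\lim_{n\to\infty}\frac1n\,\lim_{\lambda\to0}\frac{c_n-c_0}{\lambda^2}.\tag{5.6}$$

*Proof.* By Lemmas 3.1 and 3.3, $\|\mathcal RM-\mathcal R\tilde M\|\le\frac12\|M-\tilde M\|+C|c-\tilde c|$. Combine this with (5.2) and treat $M,\kappa_2,\kappa_4,\kappa_3$ in this order. This gives (5.5).

For the metric $\tilde g$ and fixed $k$, the state $\mathbf s_k$ converges as $\lambda\to0$. The limits form a bounded solution of (5.3) without errors, whose couplings are constant and equal to $c(\tilde g)$. Applying (5.5) to this sequence and its shift shows that it converges exponentially fast to a fixed point. The Lipschitz property is another application of (5.5), and (5.6) follows from (5.4). The condition $DM[0]=0$ holds at level $0$ and is preserved by $\mathcal R$. ∎

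### 5.2 The one-loop coefficient

Formula (5.6) reduces the computation to perturbation theory with fixed cutoffs. We use the expansion in normal coordinates of the background field method [AFM81, Fri85].

**Proposition 5.3.** For every admissible metric,
$$\mathcal I(\mathbf s^*(\tilde g))=\frac{\log L}{4\pi}\,Dc(\tilde g)\big(-2\,\mathrm{Ric}(\tilde g)\big).$$

*Proof.* Fix $n$ and put $\ell=L^n$ and $v=(\log\ell)/2\pi$. We express everything in the units of level $0$ and in a $\tilde g$-orthonormal basis $(e_a)$. By (5.6), it is enough to compute the coefficient of $\lambda^2$ in $c_n$ up to $O(\sqrt n)$. The truncations play no role in this coefficient.

We add a constant $\delta^2h$ to the bare force, and we take the background $J_1=\delta\,\mathsf j(\delta x_1)$, $J_2=0$, where $\mathsf j$ is smooth and compactly supported. Put $j=\mathsf j(0)$ and $j'=\mathsf j'(0)$. Let $F=F_n[J]$, and let a superscript $(m)$ denote the coefficient of $\lambda^m$. At the origin,
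$$\mathbb EF^{(2)}=\delta^2\big(a^{(2)}j'+b^{(2)}(j,j)+\mathsf dh\big)+O_n(\delta^3),$$
which defines a matrix $\mathsf d$. For $J=0$ and $h=0$, Gaussian integration by parts gives $\langle F^{(3)},F^{(1)}\rangle=\langle F^{(3)},\zeta\rangle=2\mathsf d$. Hence
$$\Sigma^{(2)}=2\mathsf d+2\mathsf d^T+\langle F^{(2)},F^{(2)}\rangle.\tag{5.7}$$

*Step 1: a covariant identity.* Let $\psi$ have current $J$. Applying Proposition 2.4 $n$ times gives
$$u=\psi e^{\eta_n}\cdots e^{\eta_1}=\mathrm{Exp}_\psi(w),$$
where $\mathrm{Exp}$ is the Riemannian exponential and $w$ is a function of the $\eta_k$. Let $\mathcal E(u)=\partial_tu-\nabla_i\partial_iu$. By (2.4), $\mathcal E(u)=\delta^2h+\lambda\zeta$ at any point where $\mathcal L\psi=F$. This can be arranged at any given point without changing $J$, by multiplying $\psi$ on the left by a function of time.

Let $\gamma=\mathrm{Exp}_\psi(rw)$ and $W=\partial_r\gamma$, and use the convention $\mathrm{Ric}\,X=\sum_aR(X,e_a)e_a$. Commuting covariant derivatives gives
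$$\begin{aligned}\nabla_r\mathcal E(\gamma)&=(\nabla_t-\nabla_i\nabla_i)W-R(W,\partial_i\gamma)\partial_i\gamma,\\ \nabla_r^2\mathcal E(\gamma)&=R(W,\mathcal E(\gamma))W-(\nabla_{\partial_i\gamma}R)(W,\partial_i\gamma)W-(\nabla_WR)(W,\partial_i\gamma)\partial_i\gamma+R\star(W,\nabla_iW,\partial_i\gamma),\end{aligned}$$
where $R\star$ denotes a fixed contraction with the curvature. The trivialised velocity of $\gamma$ solves $\partial_rW=-\Lambda(W)W$. Transporting the equation for $u$ back to $\psi$, we obtain, up to terms cubic in $w$,
$$\begin{aligned}\mathcal E_0&+(\nabla_t-\nabla_i\nabla_i)w-R(w,J_i)J_i+\tfrac12R(w,\mathcal E_0)w-\tfrac12(\nabla_{J_i}R)(w,J_i)w-\tfrac12(\nabla_wR)(w,J_i)J_i\\&+R\star(w,\nabla_iw,J_i)=\Big(1+\Lambda(w)+\tfrac12\Lambda(w)^2-\tfrac12\Lambda(\Lambda(w)w)\Big)(\delta^2h+\lambda\zeta).\end{aligned}\tag{5.8}$$
Here $\mathcal E_0=F-B_{\tilde g}(J_i,J_i)$, $\nabla_i=\partial_i+\Lambda(J_i)$ and $\nabla_t=\partial_t+\Lambda(\partial_iJ_i+F)$.

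As in Lemma 3.3, $\eta_k^{(0)}=O_n(\delta^3)$ and $\mathcal E_0^{(0)}=\delta^2h+O_n(\delta^3)$. By symmetry, $\mathbb Ew^{(2)}$ is $\delta^2$ times a slowly varying function, up to $O_n(\delta^3)$. Therefore neither $w^{(0)}$ nor $w^{(2)}$ contributes to the expectation of (5.8) at order $\lambda^2\delta^2$.

*Step 2: the terms linear in the noise.* Write $w^{(1)}=w_0+\delta w_1+\delta^2w_2+\dots$ and $F^{(1)}=\phi_0+\delta\phi_1+\delta^2\phi_2+\dots$. Then $w_0=\bar K_n*\zeta$ and $\phi_0=\bar\rho_n*\zeta$. Since $\int G(t,x)^2dx=1/(8\pi t)$, (3.2) gives
$$\mathbb E\,w_0w_0^T=v\,\mathrm{Id}+O(1).\tag{5.9}$$
We claim that, at the origin,
$$\|\phi_d\|_{L^2}=O(\ell^{d-2})\ \ (d\le2),\qquad\|w_d\|_{L^2}=O(\ell^d)\ \ (d=1,2),\qquad\mathbb E\,w_2\zeta^T=O(1).\tag{5.10}$$

In the units of level $k$, the parameter $\delta$ becomes $\delta L^k$, and $|\!|\!|F_k^{(1)}|\!|\!|=O(1)$ by Proposition 4.2. Consider next the derivatives with respect to the constant added to the bare force. The derivative of $F_k^{(0)}$ is $O(L^{2k})$: its value at $J=0$ is exactly $L^{2k}\mathrm{Id}$, and by (3.1) the rest is amplified by at most $CL$ per step. By (4.2) and (3.3), the derivative of $F_k^{(1)}$ is then $O(L^{2k})$ as well. With Lemma 3.2, this gives the bound on $\phi_d$.

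The force $F_k^{(1)}$ enters $w^{(1)}$ through $\eta_{k+1}$ and through the finer levels. Its effect on the latter is damped geometrically by (3.4). Its contribution to $w_d$ is therefore $O(L^{kd})$, and the sum over $k<n$ is $O(\ell^d)$ for $d\ge1$.

To estimate $\mathbb E\,w_2\zeta^T$, replace $F_k^{(1)}$ by its covariance with $\zeta(0)$. This is the response of $F_k$ to a perturbation of the bare force with bounded support. By causality, only a time interval of length $O(L^{-2k})$ at level $k$ matters. Each step convolves with the bounded kernel $\rho$, and so gains the length of that interval. The response and its derivative in $h$ are thus $O(C_L^kL^{-k^2})$, which is summable against $L^{2k}$. This proves (5.10).

In particular, by (5.9), (5.10) and the Cauchy–Schwarz inequality, the terms $\Lambda(w^{(1)})\zeta$ and $\Lambda(F^{(1)})w^{(1)}$ contribute $O(\sqrt n)$ to the expectation of (5.8).

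*Step 3: the term $R\star$.* We show that the coefficient of $\delta$ in $\mathbb E\,w^{(1)}(\nabla_1w^{(1)})^T$ is $O(1)$. The coefficient of $\delta^0$ vanishes by parity. At order $\lambda\delta$, (5.8) reads
$$(\partial_t-\Delta)w_1=2\Lambda(j)\partial_1w_0-\phi_1,$$
an identity between stationary fields. We compute $\mathbb E\,w_1(\partial_1w_0)^T$ in the Fourier variables $(\tau,p)$.

Parabolic frequencies below $1/\ell$ contribute $O(\ell^{-1}\|w_1\|_{L^2})=O(1)$. For the others we invert $\partial_t-\Delta$. The term $\phi_1$ then contributes $O(\ell\,\|\phi_1\|_{L^2})=O(1)$. In the remaining term, up to $O(1)$, we may replace the spectral density of $w_0$ by $2/(\tau^2+|p|^4)$ and restrict to $1/\ell\le|p|\le1$. Hence
$$\mathbb E\,w_1(\partial_1w_0)^T=\Lambda(j)\int_{1/\ell\le|p|\le1}\frac{4p_1^2|p|^2}{(\tau^2+|p|^4)^2}\frac{d\tau\,dp}{(2\pi)^3}+O(1)=\frac v2\Lambda(j)+O(1).$$
By stationarity and the skew-symmetry of $\Lambda(j)$, the term $\mathbb E\,w_0(\partial_1w_1)^T$ has the same value. Finally $\mathbb E\,w_0(\Lambda(j)w_0)^T=-v\Lambda(j)+O(1)$. The three leading terms cancel.

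*Step 4: conclusion.* Let $\Omega=\sum_a\Lambda(e_a)^2$. The expectation of (5.8) at order $\lambda^2\delta^2$ now gives, up to $O(\sqrt n)$,
$$a^{(2)}=0,\qquad\mathsf d=\frac v2(\mathrm{Ric}+\Omega),\qquad b^{(2)}(j,j)=\frac v2\sum_a\Big((\nabla_jR)(e_a,j)e_a+(\nabla_{e_a}R)(e_a,j)j\Big).$$
By the contracted Bianchi identity,
$$\tilde g\big(b^{(2)}(j,j),Z\big)=-v(\nabla_j\mathrm{Ric})(j,Z)+\frac v2(\nabla_Z\mathrm{Ric})(j,j).$$
This is the variation of the Levi-Civita connection in the direction $-v\,\mathrm{Ric}$.

For $J=0$ and $h=0$, equation (5.8) at order $\lambda^2$ reads
$$F^{(2)}=\Lambda(w_0)\zeta-\Lambda(\phi_0)w_0-(\partial_t-\Delta)w^{(2)}.$$
The last term does not contribute to $\langle F^{(2)},F^{(2)}\rangle$. By Wick's formula and (3.2), the middle term is $O(1)$ for the form $\langle\cdot,\cdot\rangle$.

For the first term, the direct pairing gives $2v\sum_a\Lambda(e_a)\Lambda(e_a)^T+O(1)=-2v\Omega+O(1)$. The crossed pairing is a multiple of $\int\mathsf k(z)\mathsf k(-z)\,dz$, where $\mathsf k$ is the covariance of $w_0$ with $\zeta$. By causality this integrand is supported in $|t|\lesssim1$, where it is $O((1+|x|)^{-4})$. So the crossed pairing is $O(1)$.

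Thus $\langle F^{(2)},F^{(2)}\rangle=-2v\Omega+O(\sqrt n)$, and (5.7) gives $\Sigma^{(2)}=2v\,\mathrm{Ric}+O(\sqrt n)$. This is the variation of $2\tilde g^{-1}$ in the direction $-v\,\mathrm{Ric}$. Since $v/n=(\log L)/2\pi$, the proof is complete. ∎

## 6 Main results

### 6.1 Ricci flow for the couplings

Let $s_k=k\lambda^2(\log L)/4\pi$.

**Theorem 6.1.** For small $\lambda$ and all $k$ with $s_k\le1$, the bounds of Proposition 4.2 hold, and
$$c_k=\big(0,\,B_{g_{s_k}},\,2g_{s_k}^{-1}\big)+O(\lambda),\qquad\|DM_k[0]\|=O\big(\lambda+(3/4)^k\big).$$

*Proof.* Put $e_k=\max_{j\le k}|c_j-c(g_{s_j})|$, so that $e_0=O(\lambda)$. As long as $e_k\le\theta^2$, the hypothesis of Proposition 4.2 holds. The sequence $\mathbf s^*(g_{s_k})$ satisfies (5.3), because $\mathbf s^*$ is Lipschitz. Hence (5.5) gives
$$\|\mathbf s_k-\mathbf s^*(g_{s_k})\|=O\big((3/4)^k+\lambda+e_k\big).$$
By (5.4) and Proposition 5.3,
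$$e_{k+1}\le e_k+\lambda^2\,O\big((3/4)^k+\lambda+e_k\big).$$
Gronwall's inequality gives $e_k=O(\lambda)$ for $k\lambda^2=O(1)$, so the condition $e_k\le\theta^2$ is never violated. The last claim follows from $DM^*[0]=0$. ∎

### 6.2 Convergence of the solution

Let $(\mathsf B_r)_{r\le\beta}$ be the diffusion on $\mathsf G$ that starts at the identity and has generator $\Delta_{g_{\beta-r}}$ at time $r$.

**Theorem 6.2.** Let $(\mathsf G,g)$ satisfy Assumption 2.1. There is $\beta_0>0$, depending only on $(\mathfrak g,g)$ and $\chi$, such that the following holds for $0<\beta\le\beta_0$. Let $\bar u:[0,T]\times\mathbb T^2\to\mathsf G$ be a smooth solution of the harmonic map heat flow for the metric $g_\beta$, and let $u_\varepsilon$ solve (2.1) with $u_0=\bar u(0)$.

1. The probability that $u_\varepsilon$ exists on $[0,T]$ tends to one as $\varepsilon\to0$.
2. For distinct points $z^1,\dots,z^q$ of $(0,T]\times\mathbb T^2$,
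$$\big(u_\varepsilon(z^1),\dots,u_\varepsilon(z^q)\big)\longrightarrow\big(\bar u(z^1)\mathsf B^1_\beta,\dots,\bar u(z^q)\mathsf B^q_\beta\big)\quad\text{in law},$$
where the $\mathsf B^j$ are independent copies of $\mathsf B$.

*Proof.* Let $n$ be the level at which the period $P=(\varepsilon L^n)^{-1}$ lies in $[\lambda^{-1/10},L\lambda^{-1/10})$. Then $s_n\le\beta$ and $s_n\to\beta$. We write $F_k^{\rm per}$ for the periodic model.

*Step 1: no large field occurs.* On any ball of radius $P/3$ at a level $k\le n$, the periodic noise can be coupled to agree with the white noise on $\mathbb R\times\mathbb R^2$. By Lemma 3.4, Proposition 4.2 and Theorem 6.1,
$$\mathbb P\Big(\sup_{|y-z|\le3}\|\hat F_k^{\rm per}\|_y>\theta\Big)\lesssim e^{-c\theta^2/\lambda^2}=\varepsilon^{c\theta^2/(4\pi\beta)}.$$
Up to the macroscopic time $T$, all the levels together contain $O((1+T)\varepsilon^{-4})$ unit boxes. Choose $\beta_0\le1$ such that $c\theta^2/(4\pi\beta_0)\ge5$. With probability tending to one, we then have, up to time $T$,
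$$F_k^{\rm per}=\hat F_k^{\rm per}\quad(k\le n),\qquad\|F_n^{\rm per}-M_n^+\|_z\le\lambda^{1/2}.\tag{6.1}$$

*Step 2: the effective equation.* We work on the event (6.1) and in the units of level $n$, so that $t\le TP^2$. Extend $\bar u$ to be constant in time outside its interval of definition. Its current $\bar J$ has norm $O(1/P)$. In this step $\bar C$ denotes constants that may depend on $\bar u$, $L$ and $\theta$.

We look for $\psi=\bar ue^w$, with $w=0$ for $t\le0$, such that $\mathcal L\psi=F_n^{\rm per}[\bar J^w]$ for $t>0$. By (2.2) this means $w=G*(\mathbf 1_{t>0}\Psi(w))$, where
$$\Psi(w)=T(w)^{-1}\Big(F_n^{\rm per}[\bar J^w]-e^{-\mathrm{ad}\,w}\mathcal L\bar u+\partial_i(e^{-\mathrm{ad}\,w})\bar J_i+\partial_i(T(w))\partial_iw\Big).$$
Let $\mathsf n_t(w)$ be the supremum of $P|\nabla w|_z^++(1+P\|\bar J\|)|w|_z^+$ up to time $t$. On the set $\mathsf n_t\le1$, a variation of $w$ changes $\bar J^w$ by at most $CP^{-1}\mathsf n_t(\delta w)$.

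By (6.1) and Lemma 3.4, $F_n^{\rm per}$ is the sum of $M_n$, a symmetric force of local norm $\lesssim\theta e^{-\sqrt t}$, and an error of norm $\lambda^{1/2}=o(P^{-2})$. Recall also that $\mathcal L\bar u=B_{g_\beta}(\bar J_i,\bar J_i)$. Lemma 3.2, Theorem 6.1 and causality therefore give
$$|\Psi(0)|_z\le P^{-2}\big(o(1)+\bar Ce^{-\sqrt t}\big),\qquad|\Psi(w)-\Psi(w')|_z\le\big(\bar CP^{-2}+C\theta P^{-1}e^{-\sqrt t}\big)\,\mathsf n_t(w-w').$$
We use $\|\nabla G(t,\cdot)\|_{L^1}\lesssim t^{-1/2}$, and recover the time derivatives from the equation. In the norm $\sup_te^{-\mu t/P^2}\mathsf n_t$, the map $w\mapsto G*(\mathbf 1_{t>0}\Psi(w))$ then has Lipschitz constant $\bar C\mu^{-1/2}+C\theta+o(1)$, and it sends $0$ to an element of norm $o(1)$. For a large fixed $\mu$, it has a fixed point with $\mathsf n_{TP^2}(w)=o(1)$. In particular $\psi\to\bar u$ uniformly.

By Proposition 2.4 and (6.1), the map
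$$\psi\,e^{\eta_n}\cdots e^{\eta_1}\tag{6.2}$$
solves (2.1) on $[0,T]$ and equals $u_0$ at time $0$. By uniqueness it is $u_\varepsilon$. This proves the first claim.

*Step 3: decoupling of the scales.* Fix a macroscopic point $z$ with $t>0$. From now on all the $\eta_k$ are evaluated at $z$. Let $m$ be the smallest integer with $(3/4)^m\le\lambda^{10}$.

The function $\eta$ vanishes when $J=0$ and the force is $M_k^+$. Iterating (3.4) therefore gives $|\eta_k|=O(P^{-1})+O(\lambda)$, the second term in every $L^p$. So the factors of (6.2) with $k\le2m$ or $k>n-2m$ can be discarded.

For the remaining $k$, we define $\tilde\eta_k$ by the same recursion as $\eta_k$, with three changes.

- The current at level $k+m$ is set to $0$.
- The factor $\mathbf 1_{t>0}$ is removed from the bare force.
- The white noise is set to $0$ outside the annulus around $z$ with radii $L^{k-2m}$ and $L^{k+2m}$, in the units of level $0$.

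By (3.4), the first change costs $O(2^{-m})$. By Lemma 3.4(1), so do the changes beyond the outer radius. The change inside the inner radius gives $\sum_y\|\delta F_{k-2m}\|_y=O(1)$, and hence costs $O(2^{-m})$ by Lemma 3.4(2). Thus
$$|\eta_k-\tilde\eta_k|=O(\lambda^{10}).$$
Families of $\tilde\eta_k$ whose indices differ by more than $4m$ are independent. For small $\varepsilon$, so are the families attached to different macroscopic points, since all the annuli have macroscopic radius at most $1/P$.

*Step 4: covariances.* We couple the noise near $z$ with that of the stationary model. By (3.4), the currents entering $\tilde\eta_k$ are $O(\lambda)$ in every $L^p$. By Theorem 6.1, $DM_k[0]=O(\lambda)$ for $k\ge m$. Hence (2.3), (4.4) and (4.5) give
$$\tilde\eta_k=K^L*X_{k-1}+O(\lambda^2)\ \text{ in }L^p,\qquad|\!|\!|X_k-\mathcal TX_{k-1}|\!|\!|_p=O(\lambda^2).$$

Group the levels into blocks of length $m'=\lfloor\lambda^{-1/10}\rfloor$, numbered from coarse to fine, and discard an incomplete last block. Let $V_l$ be the logarithm of the product of the $e^{\tilde\eta_k}$ over the $l$-th block. We set $V_l=0$ on the negligible event that some $|\tilde\eta_k|$ in the block exceeds $\lambda^{1/2}$. The $V_l$ are $1$-dependent and are $O(m'\lambda)$ in every $L^p$. Their laws are $\Gamma$-invariant, so they are centred.

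For the block $(j,j+m']$, Lemma 4.1 and the Baker–Campbell–Hausdorff formula give, in $L^p$,
$$V_l=\bar K_{m'}*X_j+O(m'^2\lambda^2),\qquad V_{l-1}=(\bar K_{2m'}-\bar K_{m'})*X_j+O(m'^2\lambda^2).$$
By (3.2), the autocorrelation of $\bar K_{m'}$ at $y$ is $m'(\log L)/4\pi+O(1+|\log|y||)$, and its correlation with $\bar K_{2m'}-\bar K_{m'}$ is $O(1)$. The covariance of $X_j$ decays exponentially and has integral $\lambda^2\Sigma_j$. With $\Delta s=s_{m'}$, Theorem 6.1 therefore gives
$$\mathbb E\,V_l\otimes V_l=2g_{s_j}^{-1}\Delta s+o(\Delta s),\qquad\mathbb E\,V_{l-1}\otimes V_l=o(\Delta s),\qquad\mathbb E|V_l|^3=o(\Delta s),\tag{6.3}$$
uniformly in $l$.

*Step 5: the invariance principle.* Let $\Pi_l=e^{V_1}\cdots e^{V_l}$. For $\Phi\in C_c^\infty(\mathsf G)$ put $\Phi_r(y)=\mathbb E[\Phi(\mathsf B_\beta)\mid\mathsf B_r=y]$. Its left-invariant derivatives are bounded, because $\mathrm{Ad}\,\mathsf B^{-1}$ solves a linear SDE and has all moments.

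We expand around $\Pi_{l-2}$, which is independent of $V_l$. In the second order terms we then replace $\Pi_{l-2}$ by $\Pi_{l-3}$. This gives
$$\mathbb E\Phi_r(\Pi_l)-\mathbb E\Phi_r(\Pi_{l-1})=\sum_{a,b}\mathbb E\big[V_{l-1}^aV_l^b+\tfrac12V_l^aV_l^b\big]\,\mathbb E(e_ae_b\Phi_r)(\Pi_{l-3})+o(\Delta s).$$
For $r=l\Delta s$, (6.3) shows that this equals $\Delta s\,\mathbb E(\Delta_{g_{\beta-r}}\Phi_r)(\Pi_{l-1})+o(\Delta s)$. The backward equation for $\Phi_r$ cancels this term. Summing over $l$, the full product converges in law to $\mathsf B_\beta$.

The same expansion applies to the product of the $e^{\eta_k}$. Indeed, we may use the inner approximation of Step 3 for all the factors coarser than a given block at once, and Lemma 3.4(2) makes the resulting errors summable. Alternatively, one can compare the two products directly. The adjoint matrices of the partial products $\Pi_l^{\pm1}$ have bounded second moments, by the above expansion applied to $|\mathrm{Ad}\,(\cdot)^{\pm1}|^2$ and Gronwall's inequality. With probability tending to one they are thus all at most $\lambda^{-2}$. The $O(\lambda^{-2})$ errors of size $O(\lambda^{10})$ then change the product by $O(\lambda^6)$.

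Since $\psi\to\bar u$ and the products at different points are independent, the second claim follows from (6.2). ∎

**Example 6.3.** Let $\mathsf G=SU(2)$ be the unit sphere of $\mathbb R^4$, so that (2.1) is a regularised Langevin dynamic for the $O(4)$ model. Then $g_s=(1-4s)g$, and the coordinate functions are eigenfunctions of $\Delta_g$ with eigenvalue $-3$. Theorem 6.2 with $q=2$ gives, for $0<t\le T$ and continuous $\varphi$,
$$\int\varphi(x)\,u_\varepsilon(t,x)\,dx\longrightarrow(1-4\beta)^{3/4}\int\varphi(x)\,\bar u(t,x)\,dx\quad\text{in probability}.$$
The exponent $3/4$ is the value at $N=4$ of the exponent $\frac{N-1}{2(N-2)}$ predicted in [Poly75]. For a non-round Berger sphere or for the Heisenberg group, the Ricci flow changes the Levi-Civita connection, so the limiting PDE differs from the noiseless version of (2.1).

## References

[AFM81] L. Alvarez-Gaumé, D. Z. Freedman, S. Mukhi. The background field method and the ultraviolet structure of the supersymmetric nonlinear σ-model. *Ann. Phys.* 134 (1981).

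[BJY80] R. Bausch, H. K. Janssen, Y. Yamazaki. On the critical dynamics of the nonlinear σ-model. *Z. Phys. B* 37 (1980).

[BCCH21] Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer. Renormalising SPDEs in regularity structures. *J. Eur. Math. Soc.* 23 (2021).

[BGHZ22] Y. Bruned, F. Gabriel, M. Hairer, L. Zambotti. Geometric stochastic heat equations. *J. Amer. Math. Soc.* 35 (2022).

[BHZ19] Y. Bruned, M. Hairer, L. Zambotti. Algebraic renormalisation of regularity structures. *Invent. Math.* 215 (2019).

[BM25] Y. Bruned, A. Minguella. Renormalisation in the flow approach for singular SPDEs. arXiv preprint (2025).

[CET23] G. Cannizzaro, D. Erhard, F. Toninelli. Weak coupling limit of the anisotropic KPZ equation. *Duke Math. J.* 172 (2023).

[CGT24] G. Cannizzaro, M. Gubinelli, F. Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. *Comm. Math. Phys.* 405 (2024).

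[CSZ17] F. Caravenna, R. Sun, N. Zygouras. Universality in marginally relevant disordered systems. *Ann. Appl. Probab.* 27 (2017).

[CSZ20] F. Caravenna, R. Sun, N. Zygouras. The two-dimensional KPZ equation in the entire subcritical regime. *Ann. Probab.* 48 (2020).

[CF24] A. Chandra, L. Ferdinand. A flow approach to the generalized KPZ equation. arXiv:2402.03101.

[CH16] A. Chandra, M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

[Duc21] P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

[DG22] A. Dunlap, Y. Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. *Ann. Probab.* 50 (2022).

[Fri85] D. Friedan. Nonlinear models in $2+\varepsilon$ dimensions. *Ann. Phys.* 163 (1985).

[GR26] S. Gabriel, T. Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.

[GK85] K. Gawędzki, A. Kupiainen. Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model. *Comm. Math. Phys.* 99 (1985).

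[GK86] K. Gawędzki, A. Kupiainen. Continuum limit of the hierarchical $O(N)$ non-linear σ-model. *Comm. Math. Phys.* 106 (1986).

[GW18] R. Grady, B. Williams. Homotopy RG flow and the non-linear σ-model. *Contemp. Math.* 718 (2018).

[GIP15] M. Gubinelli, P. Imkeller, N. Perkowski. Paracontrolled distributions and singular PDEs. *Forum Math. Pi* 3 (2015).

[Hai14] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014).

[Hoc18] A. Hocquet. Struwe-like solutions for the stochastic harmonic map flow. *J. Evol. Equ.* 18 (2018).

[Kup16] A. Kupiainen. Renormalization group and stochastic PDEs. *Ann. Henri Poincaré* 17 (2016).

[Mil76] J. Milnor. Curvatures of left invariant metrics on Lie groups. *Adv. Math.* 21 (1976).

[Pol84] J. Polchinski. Renormalization and effective Lagrangians. *Nucl. Phys. B* 231 (1984).

[Poly75] A. M. Polyakov. Interaction of Goldstone particles in two dimensions. *Phys. Lett. B* 59 (1975).

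[Ver18] R. Vershynin. *High-Dimensional Probability.* Cambridge University Press (2018).
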